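\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\usepackage[british]{babel}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\FF{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\newcommand\cX{\mathcal{X}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\Nm{\operatorname{Nm}}
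\newcommand\ord{\operatorname{ord}}
\newcommand{\Mod}[1]{\;(\mathrm{mod}\,#1)}

\begin{document}
\title[Representation functions at quadratic and cubic forms]
{Representation functions at quadratic and cubic forms, and rational points on conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a separable polynomial with arbitrarily many linear factors and, in addition, either a quadratic and a cubic factor or three quadratic factors. We prove that for all but finitely many square-free $a$ the surface $y^2-az^2=P(t)$ has a Zariski dense set of rational points as soon as it is everywhere locally soluble. We also obtain Zariski density for almost all members of families with arbitrarily many degenerate fibres of degree two or three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Matthiesen's asymptotic formula \cite{m1,m2} for linear correlations of representation functions allows one to make any number of linear forms into norms from quadratic fields simultaneously. Its main purpose is the study of conic bundles, the basic example being the generalised Ch\^atelet surface
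\begin{equation}\label{eq:chatelet}
y^2-az^2=P(t)\neq 0 .
\end{equation}
Colliot-Th\'el\`ene and Sansuc conjectured that the Brauer--Manin obstruction governs the rational points of such a surface for every separable $P$. Linear correlations settle this when $P$ splits over $\QQ$. Here we are concerned with non-linear factors.

\begin{theorem}\label{thm:surface}
Let $P\in\QQ[t]$ be non-constant and separable. Suppose that its non-linear irreducible factors are either one cubic and at most one quadratic, or at most three quadratics. The number of linear factors is arbitrary. Let $S$ be a finite set of places of $\QQ$, and let $U_v\subset\QQ_v$ be open for $v\in S$.

Then the following holds for all but finitely many square-free integers $a$. If \eqref{eq:chatelet} is soluble in every $\QQ_v$, with $t\in U_v$ when $v\in S$, then its rational solutions with $t\in U_v$ for all $v\in S$ are Zariski dense.
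\end{theorem}

In particular, all but finitely many of these surfaces satisfy the Hasse principle. Some exceptions have to be allowed, as Iskovskikh's surface $y^2+z^2=(3-t^2)(t^2-2)$ shows. To give an example, for each $n$ the rational points of
$$y^2-az^2=(t^3-2)(t^2+1)\,t(t-1)\cdots(t-n)$$
are Zariski dense for all but finitely many square-free $a$.

When the quadratic fields vary independently, the number of non-linear factors is no longer restricted.

\begin{theorem}\label{thm:quadrics}
Let $F_1,\dots,F_r\in\Z[x_1,x_2]$ be pairwise non-proportional irreducible forms, each of degree $2$ or $3$. For all but $O(H^{r-1})$ tuples of square-free integers $a_1,\dots,a_r\in[-H,H]$, the variety
\begin{equation}\label{eq:system}
y_j^2-a_jz_j^2=F_j(x_1,x_2)\neq0,\qquad 1\leq j\leq r,
\end{equation}
has a Zariski dense set of rational points provided that it is everywhere locally soluble.
\end{theorem}

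If all $F_j$ are quadratic, the equations \eqref{eq:system} define an intersection of $r$ quadrics in $\PP^{2r+1}$. The varieties of this shape treated in \cite{hb-linear,m2,bms} have every $F_j$ split over $\QQ$. Finally, the exceptions disappear when $a$ is replaced by a polynomial.

\begin{corollary}\label{cor:threefold}
Let $P$ be as in Theorem \ref{thm:surface}, and let $g\in\QQ[u]$ be separable of any positive degree. Then the threefold $y^2-g(u)z^2=P(t)$, $g(u)P(t)\neq0$, satisfies the Hasse principle and weak approximation.
\end{corollary}

The conjecture is known for conic bundles with at most five geometric degenerate fibres \cite{css,ct,ss}, and for \eqref{eq:chatelet} when $P$ is a quadratic times a quartic \cite{sd}. For an unbounded number of fibres it was proved by Browning, Matthiesen and Skorobogatov \cite{bms} when all of them are defined over $\QQ$; see also \cite{hsw}. The closest result to ours is that of Achenjang and Woo \cite{aw}, who allow one further fibre defined over an imaginary quadratic field. Given one rational point, Zariski density follows from unirationality for at most seven degenerate fibres \cite{km}, and for eight in the case of \eqref{eq:chatelet} by \cite{mestre}. The Hasse principle is also known on average over the polynomials \cite{sks,fs}. Such averages produce points of bounded height, and do not by themselves give infinitely many soluble fibres on any one surface.

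Our theorems fall short of the conjecture in two respects. We cannot identify the exceptional values of $a$. Moreover, they depend on the sets $U_v$, so we do not obtain weak approximation on an individual surface.

The proofs come down to showing that a correlation of functions
$$r_\chi(n)=\sum_{d\mid n}\chi(d)$$
is positive, where $\chi$ is a real character. We first construct a set $\cA$ of lattice points of size about $N$, at which the linear forms and one quadratic form are essentially prime, and the remaining forms have no small prime factor. On $\cA$ the divisors $1$ and $n$ supply the main term. We do not evaluate the contribution of the other divisors. Instead, an upper bound sieve shows that their distribution modulo $W$ has a density which is bounded \emph{independently of $W$}. By Parseval's identity they correlate with only boundedly many characters.

The deep input is Leng's estimate \cite{leng} for the Gowers norms of the primes, which rests on the inverse theorem of \cite{lss}. We treat the distinguished quadratic form by a second moment argument in the manner of K\'atai \cite{katai}. Its multiplicative structure was exploited in this way by Frantzikinakis and Host \cite{fh} and by Green and Sawhney \cite{gs}. The lattice point count in \S\ref{sec:noncor} follows Daniel \cite{daniel}, and the combination of prime values with reciprocity goes back to \cite{cs}. A sieve leads to boundedly many unidentified exceptions also in Heath-Brown's work \cite{hb-artin} on primitive roots.

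We write $[H]=\{1,\dots,\lfloor H\rfloor\}$, we denote averages by $\E$, and $\tau$ is the divisor function. The letter $p$ always denotes a prime.

\section{$W$-trick and the main proposition}\label{sec:W}
Fix a binary form of degree $g$ without repeated factors,
\begin{equation}\label{eq:G}
G=L_1\cdots L_s\,Q\,F_1\cdots F_r\qquad(r,s\geq1).
\end{equation}
Here the $L_i$ are linear and $Q$ is an irreducible quadratic. Each $F_j$ is an irreducible quadratic, an irreducible cubic, or a product of two irreducible quadratics. We take all irreducible factors to have integer coefficients, and write $\cF$ for the set of them.

Let $w\geq2$, and let $W$ be a positive integer whose prime divisors are exactly the primes $p\leq w$. Let $b\in\Z^2$ satisfy
\begin{equation}\label{eq:b}
\ord_p f(b)+3\leq\ord_pW\qquad(f\in\cF,\ p\leq w),
\end{equation}
and let $\cC\subset\R^2$ be a non-empty open convex cone on which $G$ does not vanish. Put
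$$\Omega=\{x\in\Z^2\cap\cC: x\equiv b\Mod{W}\}.$$
For $n\neq0$ let $n^*$ be the largest positive divisor of $n$ that is coprime to $W$. By \eqref{eq:b}, the quotient $f(x)/f(x)^*$ is constant on $\Omega$ and divides $W$, and $f(x)/f(b)$ is a square in $\QQ_p$ for $p\leq w$.

A tuple $(\chi_1,\dots,\chi_r)$ of real characters modulo $W$ is \emph{admissible} if $\chi_j(f(x)^*)=1$ for all $x\in\Omega$, all $j$ and all $f\in\cF$ dividing $F_j$. It is \emph{good} if there are infinitely many pairwise non-proportional $x\in\Omega$ such that
\begin{enumerate}[(a)]
\item each of $L_1(x)^*,\dots,L_s(x)^*,Q(x)^*$ is a prime times a square;
\item $r_{\chi_j}(f(x)^*)>0$ for all $j$ and all $f\in\cF$ dividing $F_j$.
\end{enumerate}

\begin{proposition}\label{prop:main}
There are constants $w_0$ and $C$, depending only on $G$, with the following property. Let $W,b,\cC$ be as above, with $w\geq w_0$. Then the admissible tuples which are not good are covered by sets $E_1,\dots,E_r$ such that, for each $j$ and each choice of $(\chi_i)_{i\neq j}$, at most $C$ characters $\chi_j$ give a tuple in $E_j$.
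\end{proposition}

The proof occupies \S\S\ref{sec:level}--\ref{sec:noncor}. Fix a closed box $\cB\subset\cC$ with non-empty interior, and let $N\to\infty$. For a constant $0<\delta<1/2$, to be chosen in terms of $G$, put
$$\cL=\log N,\quad z=N^\delta,\quad \cX=\Omega\cap N\cB,\quad X=\frac{N^2\vol\cB}{W^2},$$
$$\Theta=\prod_{p<z}(1-1/p)^{-1}\asymp\delta\cL .$$
An integer is \emph{rough} if it has no prime factor in the interval $(w,z)$. For a binary form $\Phi$ let $\varrho_\Phi(e)$ be the proportion of $v\in(\Z/e\Z)^2$ with $\Phi(v)=0$, and put
$$V_\Phi=\prod_{w<p<z}(1-\varrho_\Phi(p)).$$
If $\Phi$ is non-zero modulo $p$, has degree between $1$ and $2g$, and has $\rho$ roots in $\PP^1(\FF_p)$, then
\begin{equation}\label{eq:local}
1-\varrho_\Phi(p)=\Big(1-\frac1p\Big)\Big(1-\frac{\rho-1}{p}\Big)=1-\frac{\rho}{p}+O(p^{-2}),
\end{equation}
and $\varrho_\Phi(p)\leq(\deg\Phi)/p$. We take $w_0\geq8g$ so large that $G$ is non-zero and has no repeated factor modulo any $p>w_0$.

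The uniformity in $W$ is essential, so we adopt the following convention. Implied constants depend only on $G$ unless we say otherwise. The terms $o(1)$, and the point from which $N$ is large enough, may also depend on $W,b,\cB$ and the other fixed parameters.

We use the fundamental lemma of the sieve \cite[Lemma 6.3]{ik} in the following form. Let $(a_n)$ be non-negative and finitely supported, and let $\Pi$ be a product of distinct primes less than $y$. Suppose that $\sum_{d\mid n}a_n=\gamma(d)Y+r_d$ for $d\mid\Pi$, where $\gamma$ is multiplicative and $0\leq\gamma(p)\leq\min(1/2,3g/p)$. Then for $u\geq1$,
\begin{equation}\label{eq:FL}
\sum_{(n,\Pi)=1}a_n=(1+O(e^{-u}))\,Y\prod_{p\mid\Pi}(1-\gamma(p))
+O\Big(\sum_{d\mid\Pi,\ d\leq y^u}|r_d|\Big).
\end{equation}

\section{A level of distribution for linear correlations}\label{sec:level}
In this section $P$ denotes a non-constant binary form. Fix $A\geq1$, and consider $P$ together with linear forms $\ell_1,\dots,\ell_m$, where $m\geq0$. These forms may depend on $N$. We assume that
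\begin{enumerate}[(i)]
\item their coefficients are integers of absolute value at most $\cL^A$;
\item the $\ell_i$ are pairwise non-proportional and do not divide $P$;
\item $\Phi=\ell_1\cdots\ell_mP$ has degree at most $2g$ and is non-zero modulo every $p>w$;
\item each $\ell_i$ is congruent modulo $W$ to one of $L_1,\dots,L_s$, and does not vanish on $\cB$.
\end{enumerate}

\begin{proposition}\label{prop:sieve}
Put $\eps=e^{-1/(2\delta)}$. Uniformly in the forms above,
$$\sum_{\substack{v\in\cX\\ P(v)\text{ rough}}}\ \prod_{i=1}^m\Lambda(\ell_i(v)^*)
=(1+O(\eps)+o(1))\,X\,\Theta^m\,V_\Phi .$$
\end{proposition}

For a real function $f$ and an interval $I\subset\Z$, the number $\|f\|_{U^k(I)}^{2^k}$ is the average of $\prod_{\omega\in\{0,1\}^k}f(j_\omega)$ over all parallelepipeds $j_\omega=j+\omega\cdot h$ with vertices in $I$. Put $N'=\lceil N\cL^{A+1}\rceil$ and $R=\exp((\log N')^{1/10})$, and let
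$$\Lambda^\sharp(n)=\prod_{p<R}\frac{p}{p-1}1_{p\nmid n}.$$
Leng \cite[\S5]{leng} proved that, for all $k$ and $B$,
\begin{equation}\label{eq:leng}
\|\Lambda-\Lambda^\sharp\|_{U^k([N'])}\ll_{k,B}(\log N')^{-B}.
\end{equation}
(The correction for a possible exceptional zero is absorbed in this error by \cite[Theorem 2.5]{tt} and Siegel's theorem.) We combine this with a form of the generalised von Neumann inequality.

\begin{lemma}\label{lem:gvn}
Let $\psi_1,\dots,\psi_k$ be non-zero, pairwise non-proportional linear forms on $\Z^2$ with integer coefficients bounded by $L\geq1$. Let $\cU\subset[-Z,Z]^2$ be a box, where $Z\geq1$. Let $f_1,\dots,f_k:\Z\to[-1,1]$, with $f_1$ supported on an interval $I\subset[-2LZ,2LZ]$. Then
$$\sum_{h\in\cU\cap\Z^2}\prod_{i=1}^kf_i(\psi_i(h))\ll_k L^4Z^2\log^2(2LZ)\,\|f_1\|_{U^{k+1}(I)}.$$
\end{lemma}

\begin{proof}
If $k=1$, adjoin a second form, with $f_2=1$. Choose a prime $p$ between $100L^2Z$ and $200L^2Z$. Restrict the $f_i$ to $[-2LZ,2LZ]$ and regard them as functions on $\FF_p$. The forms remain pairwise independent. The Fourier coefficients of $1_\cU$ on $\FF_p^2$ have $\ell^1$-norm $O(\log^2p)$, and each character of $\FF_p^2$ can be absorbed by modulating $f_1$ and $f_2$. The usual Cauchy--Schwarz argument (cf.\ \cite[Appendix C]{gt}) bounds each resulting average over $\FF_p^2$ by $\|f_1\|_{U^{k+1}(\FF_p)}$. This norm is invariant under modulation, and is at most $\|f_1\|_{U^{k+1}(I)}$.
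\end{proof}

\begin{lemma}\label{lem:level}
Let $d$ run over the square-free integers $d\leq N^{1/2}$ coprime to $W$. For every $B$,
$$\sum_d\Big|\sum_{\substack{v\in\cX\\ d\mid P(v)}}\Big(\prod_i\Lambda(\ell_i(v)^*)-\prod_i\Lambda^\sharp(\ell_i(v)^*)\Big)\Big|=o(N^2\cL^{-B}).$$
\end{lemma}

\begin{proof}
In this proof implied constants may depend on all fixed parameters, but exponents $O(1)$ depend only on $A$ and $g$. We may assume that $m\geq1$. Write $v=b+Wu$, so that $u$ runs over the integer points of a box $\cU$ with sides $\asymp N$, and put $P_0(u)=P(b+Wu)$. By (iv) we have $\ell_i(v)^*=\psi_i(u)\in[N']$, where $\psi_i$ is affine-linear with integer coefficients. Its linear part $\dot\psi_i$ is proportional to $\ell_i$ and has coefficients at most $L=\cL^{A+1}$.

By telescoping, it suffices to bound $\sum_d|T_d|$, where
$$T_d=\sum_{u\in\cU,\ d\mid P_0(u)}\ \prod_if_i(\psi_i(u)).$$
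Here the $f_i:\Z\to[-1,1]$ are supported on $[N']$ and, after relabelling, $f_1=(\Lambda-\Lambda^\sharp)/(2\cL)$ on $[N']$.

Let $H=\cL^{B_1}$ with $B_1$ large, and put $Y=N/H^2$. If $q\leq Y$ is a multiple of $d$ and $h\in[H]^2$, then the shift $u\mapsto u+qh$ preserves the condition $d\mid P_0(u)$. That condition defines at most $\tau(d)^{O(1)}d$ residue classes, and $|qh|\ll N/H$. The shift therefore changes $T_d$ by $O(\tau(d)^{O(1)}N^2/(dH))$. We average over $q$ and $h$, and apply Lemma \ref{lem:gvn} to the sum over $h$. With
$$I=[-2LH,2LH],\qquad \Psi(n,q)=\|j\mapsto f_1(n+qj)\|_{U^{m+1}(I)},$$
this gives
$$T_d\ll\cL^{O(1)}\frac dY\sum_{\substack{q\leq Y\\ d\mid q}}\ \sum_{\substack{u\in\cU\\ d\mid P_0(u)}}\Psi(\psi_1(u),q)+\frac{\tau(d)^{O(1)}N^2}{dH}.$$

Let $e$ be a primitive vector in the kernel of $\ell_1$. The points of $\cU$ with $\psi_1(u)=n$ have the form $u_0+je$, with $j$ in an interval of length $O(N)$. The polynomial $j\mapsto P_0(u_0+je)$ has leading coefficient $W^{\deg P}P(e)$, and $0<|P(e)|\leq\cL^{O(1)}$ by (i) and (ii). Hence at most $\cL^{O(1)}\tau(d)^{O(1)}N/d$ of these points satisfy $d\mid P_0(u)$. Summing over $d$, we obtain
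$$\sum_d|T_d|\ll\cL^{O(1)}N^2\Big(\E_{n\in[N'],\,q\in[Y]}\,\tau(q)^{O(1)}\Psi(n,q)+H^{-1}\Big).$$

Put $k=2^{m+1}$. By H\"older's inequality the last average is at most $\cL^{O(1)}(\E_{n,q}\Psi^k)^{1/k}$. Now $\E_{n,q}\Psi^k$ is the average, over parallelepipeds $(j_\omega)$ in $I$, of
$$\E_{n\in[N'],\,q\in[Y]}\prod_\omega f_1(n+j_\omega q).$$
A proportion $O(1/H)$ of the parallelepipeds have a repeated vertex. For the others the forms $n+j_\omega q$ are pairwise non-proportional, and Lemma \ref{lem:gvn} applies again. Thus
$$\E_{n,q}\Psi^k\ll H^{-1}+\cL^{O(1)}H^6\|f_1\|_{U^{k+1}([N'])}\ll H^{-1},$$
by \eqref{eq:leng}. It remains to take $B_1$ large enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
Put $\ell=\ell_1\cdots\ell_m$, and let $d$ be as in Lemma \ref{lem:level}. Consider the sum of $\prod_i\Lambda^\sharp(\ell_i(v)^*)$ over those $v\in\cX$ which lie in one class $\beta$ modulo $d$. It vanishes if some prime $p<R$ divides both $d$ and $\ell(\beta)$. Otherwise we evaluate it by \eqref{eq:FL}, sifting $\ell(v)$ by the primes $w<p<R$ with $p\nmid d$, at level $N^{1/10}$. The class has approximately $X/d^2$ elements, the remainders total $N^{6/5+o(1)}/d$, and $u\gg\cL^{9/10}$. Summing over the classes with $d\mid P(\beta)$, we find that for every $B$
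$$\sum_{v\in\cX,\ d\mid P(v)}\ \prod_i\Lambda^\sharp(\ell_i(v)^*)=(1+o(\cL^{-B}))\,\gamma(d)\,Y_0,$$
where
$$Y_0=X\prod_{p<R}(1-1/p)^{-m}\prod_{w<p<R}(1-\varrho_\ell(p)).$$
The multiplicative function $\gamma$ is given by
$$1-\gamma(p)=\frac{1-\varrho_\Phi(p)}{1-\varrho_\ell(p)}\quad(w<p<R),\qquad\gamma(p)=\varrho_P(p)\quad(p\geq R).$$
In particular $0\leq\gamma(p)\leq3g/p<1/2$.

By Lemma \ref{lem:level} we may now apply \eqref{eq:FL} at level $N^{1/2}$ to the values $P(v)$, weighted by $\prod_i\Lambda(\ell_i(v)^*)$. The sum in the proposition equals
$$(1+O(\eps)+o(1))\,Y_0\prod_{w<p<z}(1-\gamma(p)).$$
A prime $p\geq R$ is too large to divide the resultant of two of the forms $\ell_1,\dots,\ell_m,P$. For such $p$, \eqref{eq:local} gives
$$1-\varrho_P(p)=(1-1/p)^{-m}(1-\varrho_\Phi(p))(1+O(p^{-2})).$$
The proposition follows.
\end{proof}

\section{The quadratic form and its majorant}\label{sec:Q}
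Our next task is to make $Q$ prime as well. Write $Q=\alpha_0x_1^2+\alpha_1x_1x_2+\alpha_2x_2^2$ and $D=\alpha_1^2-4\alpha_0\alpha_2$, and suppose that $w_0\geq|2\alpha_0D|$. Let
$$\cP=\{v\in\cX:Q(v)^*\text{ is prime}\},\qquad\nu(v)=1_{Q(v)\text{ rough}}.$$
For large $N$ we have $1_\cP\leq\nu$ on $\cX$.

\begin{lemma}\label{lem:mitsui}
We have $|\cP|=(1+o(1))X\Theta V_Q/(2\cL)$. In particular, $|\cP|\gg\delta XV_Q$.
\end{lemma}

\begin{proof}
Let $K=\QQ(\sqrt D)$, with character $\chi_K$. We use Mitsui's prime number theorem \cite{mitsui}, in the form of \cite[Theorem 3.1.1]{kai}. Fix ideals $\mathfrak a,\mathfrak q$ and a class generating $\mathfrak a/\mathfrak{aq}$, and let $\xi$ run over the elements of this class in large dilates of a fixed bounded convex open set. The theorem says that the mean of $1_{\xi\mathfrak a^{-1}\text{ prime}}\log\Nm(\xi\mathfrak a^{-1})$ tends to
\begin{equation}\label{eq:mitsui}
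L(1,\chi_K)^{-1}\prod_{\mathfrak p\mid\mathfrak q}(1-1/\Nm\mathfrak p)^{-1}.
\end{equation}

The element $\xi(v)=2\alpha_0v_1+(\alpha_1+\sqrt D)v_2$ has norm $4\alpha_0Q(v)$, and the index of $\xi(\Z^2)$ in $\mathcal O_K$ has no prime factor above $w$. For large fixed $k$, the set $\xi(b+W\Z^2)$ is therefore a union of classes modulo $W^k$. By \eqref{eq:b}, each of them generates some $\mathfrak a/\mathfrak{aq}$, where $\mathfrak{aq}=(W^k)$ and $\mathfrak q$ has the same prime divisors as $(W)$. On this class $\Nm(\xi(v)\mathfrak a^{-1})=Q(v)^*$. Prime ideals of degree two account for at most $N^{1+o(1)}$ points. Finally, \eqref{eq:local} shows that $\Theta V_Q$ tends to
$$\prod_{p\leq w}(1-1/p)^{-1}\prod_{p>w}(1-\chi_K(p)/p),$$
which is \eqref{eq:mitsui}.
\end{proof}

Put $F=F_1\cdots F_r$ and $G_1=G/Q$. For a matrix $M$ write $V(M)=V_\Phi$, where $\Phi=Q\cdot(G_1\circ M)$.

\begin{proposition}\label{prop:A}
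One can choose $\delta$ and $w_0$, depending only on $G$, so that the following holds for $w\geq w_0$ and all large $N$. There is a non-singular integer matrix $M\equiv I\Mod{W}$, with entries at most $\cL^{O(1)}$, such that $M\cB\subset\cC$, the quotient $(Q\circ M)/Q$ is the square of an integer, and $G_1\circ M$ is non-zero modulo every $p>w$. Moreover, the set
$$\cA=\{v\in\cP:\ L_1(Mv)^*,\dots,L_s(Mv)^*\text{ are prime},\ F(Mv)\text{ is rough}\}$$
satisfies $|\cA|\gg XV(M)$, and $f(Mv)^*=N^{\deg f+o(1)}$ for $v\in\cX$ and $f\in\cF$.
\end{proposition}

\begin{proof}
The matrix
$$J=\begin{pmatrix}-\alpha_1&-2\alpha_2\\2\alpha_0&\alpha_1\end{pmatrix}$$
satisfies $J^2=DI$ and $Q((\lambda I+\mu J)v)=(\lambda^2-D\mu^2)Q(v)$. Its eigenlines are the zeros of $Q$. Let $T=\lceil\cL^{2g+1}\rceil$, and for $T<n\leq2T$ put
$$M_n=((1+nW)I+WJ)^2 .$$
We shall take $M$ to be one of these matrices. Since $M_n/(1+nW)^2\to I$, we have $M_n\cB\subset\cC$, and the values $f(M_nv)^*$ have the stated size. Modulo $p>w$ the matrix $(1+nW)I+WJ$ has distinct eigenvalues. Thus $M_n$ is either invertible modulo $p$, or its image is a line on which $Q$ vanishes. In both cases $G_1\circ M_n$ is non-zero modulo $p$. So only the lower bound for $|\cA|$ remains to be proved.

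Consider the polynomial
$$\Delta_0(u,u')=(u^2-D)(u'^2-D)\operatorname{Res}\big(G_1\circ(uI+J)^2,\ G_1\circ(u'I+J)^2\big).$$
Over $\overline\QQ$, identify the complement in $\PP^1$ of the zeros of $Q$ with the multiplicative group. Then $(uI+J)^2$ acts as multiplication by $(u+\sqrt D)^2/(u-\sqrt D)^2$. All zeros of $G_1$ lie in this complement, so $\Delta_0$ is not identically zero. Let $w_0$ exceed the content of $\Delta_0$, and put
$$\Delta(n,n')=W^{\deg\Delta_0}\Delta_0(n+1/W,\ n'+1/W).$$
This is an integer polynomial of degree $O(1)$ which is non-zero modulo every $p>w$. If $p>w$ does not divide $\Delta(n,n')$, then $Q$, $G_1\circ M_n$ and $G_1\circ M_{n'}$ are pairwise coprime modulo $p$.

Define the normalised weights
$$h_n(v)=\frac{V_Q}{\Theta^sV(M_n)}\,1_{F(M_nv)\text{ rough}}\prod_{i=1}^s\Lambda(L_i(M_nv)^*).$$
They satisfy
\begin{equation}\label{eq:hbound}
0\leq h_n\ll\delta^{-s}V_Q/V(M_n)\ll\delta^{-s}\cL^g .
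\end{equation}
By Proposition \ref{prop:sieve}, both $\sum_{\cX}\nu$ and $\sum_\cX\nu h_n$ equal $(1+O(\eps)+o(1))XV_Q$. If $\Delta(n,n')\neq0$, the same proposition applies to $\Phi=Q\cdot(G_1\circ M_n)(G_1\circ M_{n'})$ with $m=2s$, and yields
$$\sum_\cX\nu h_nh_{n'}=(1+O(\eps)+o(1))XV_Q\,\mathfrak S(n,n'),\qquad
\mathfrak S(n,n')=\frac{V_QV_\Phi}{V(M_n)V(M_{n'})}.$$

By \eqref{eq:local}, the factor of $\mathfrak S(n,n')$ at $p$ is $1+O(p^{-2})$ if $p\nmid\Delta(n,n')$, and is $1+O(1/p)$ in any case. Hence
$$\mathfrak S(n,n')\leq(1+O(1/w))\sum_{\substack{d\mid\Delta(n,n')\\(d,W)=1}}\frac{\mu^2(d)\tau(d)^{O(1)}}{d}.$$
The terms with $d>\sqrt T$ contribute $T^{-1/2+o(1)}$, by the divisor bound. For $d\leq\sqrt T$, the proportion of pairs with $d\mid\Delta(n,n')$ is $O(\tau(d)^{O(1)}/d)$. Consequently
$$\E_{n,n'}\,1_{\Delta(n,n')\neq0}\,\mathfrak S(n,n')\leq1+O(1/w)+o(1).$$
The pairs with $\Delta(n,n')=0$ form a proportion $O(1/T)$. By \eqref{eq:hbound} they contribute $o(XV_Q)$ to $\E_{n,n'}\sum\nu h_nh_{n'}$. Expanding the square, we conclude that
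$$\sum_{v\in\cX}\nu(v)\big(\E_nh_n(v)-1\big)^2\leq\big(O(\eps+1/w)+o(1)\big)XV_Q .$$

Since $1_\cP\leq\nu$, Lemma \ref{lem:mitsui} gives
$$\E_{v\in\cP}\big(\E_nh_n(v)-1\big)^2\leq O\big(\delta^{-1}(e^{-1/(2\delta)}+1/w)\big)+o(1).$$
The implied constant depends only on $G$. We fix $\delta$, and then $w_0$, so that the right hand side is less than $1/4$ for large $N$. Then $\sum_{v\in\cP}h_n(v)\geq|\cP|/2$ for some $n$, and we take $M=M_n$. By \eqref{eq:hbound} and Lemma \ref{lem:mitsui}, we have $h_n(v)>0$ for $\gg XV(M)$ points $v\in\cP$. For at most $N^{3/2+o(1)}$ of them some $L_i(Mv)^*$ is a proper prime power, and the others belong to $\cA$.
\end{proof}

\section{The non-correlation estimate}\label{sec:noncor}
From now on $\delta$, $M$ and $\cA$ are as in Proposition \ref{prop:A}. Note that $|\cA|=N^{2+o(1)}$.

\begin{lemma}\label{lem:divisors}
Fix $0<\eta<1$. Let $\cD$ be any set of positive integers $d\leq N^{2-\eta}$ without prime factors below $z$. Then for each $j$,
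$$\E_{v\in\cA}\,|\{d\in\cD:d\mid F_j(Mv)\}|\leq O_\eta\Big(\sum_{d\in\cD}\frac1d\Big)+o(1).$$
\end{lemma}

\begin{proof}
Let $v\in\cA$ and $d\in\cD$ with $d\mid F_j(Mv)$. The matrix $M$ is invertible modulo $d$, because $|\det M|<z$. No prime factor of $d$ divides $v$, because $Q(v)^*$ is prime. So $Mv$ defines a root of $F_j$ in $\PP^1(\Z/d\Z)$. As $d$ has at most $2/\delta$ prime factors, Hensel's lemma shows that there are $O(1)$ such roots. Thus $v$ lies in one of $O(1)$ lattices $\Gamma\subset\Z^2$ of index $d$, on each of which $d$ divides $F_j\circ M$.

Let $\lambda(\Gamma)\ll\sqrt d$ be the length of a shortest non-zero vector of $\Gamma$. Put $y=N^{\delta\eta/10}$ and $\Phi=Q\cdot(G_1\circ M)$. For $v\in\cA$ the value $\Phi(v)$ has no prime factor in $(w,y)$. If $e$ is a product of distinct primes from that interval, then $d$, $e$ and $W$ are pairwise coprime. Counting lattice points in cosets of $eW\Gamma$ therefore gives
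$$|\{v\in\cX\cap\Gamma:e\mid\Phi(v)\}|=\varrho_\Phi(e)\frac Xd+O_\cB\Big(\frac{e^2N}{\lambda(\Gamma)}\Big).$$
By \eqref{eq:FL} with $u=1$,
$$|\cA\cap\Gamma|\leq O\Big(\frac Xd\prod_{w<p<y}(1-\varrho_\Phi(p))\Big)+O_\cB\Big(\frac{y^3N}{\lambda(\Gamma)}\Big).$$
Since $\varrho_\Phi(p)\leq g/p$, the product is $O_\eta(V(M))$. By Proposition \ref{prop:A}, the first term is $O_\eta(|\cA|/d)$.

To sum the second term, let $v_0$ be a shortest non-zero vector of $\Gamma$. Then $d$ divides $F_j(Mv_0)$, which is non-zero because $F_j$ has no linear factor. So each $v_0$ arises from at most $N^{o(1)}$ pairs $(d,\Gamma)$. The total is at most
$$y^3N^{1+o(1)}\sum_{0<|v_0|\ll N^{1-\eta/2}}\frac1{|v_0|}\leq y^3N^{2-\eta/2+o(1)}=o(|\cA|).\qedhere$$
\end{proof}

We need two estimates for sums over integers $1<d\leq N^2$ without prime factors below $z$. For $\beta$ coprime to $W$ and fixed $0<\eta<1/4$,
\begin{equation}\label{eq:mertens}
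\sum_{d\equiv\beta\Mod{W}}\frac1d\ll\frac1{\varphi(W)},\qquad
\sum_{N^{1-\eta}<d\leq N^{1+\eta}}\frac1d\ll\eta .
\end{equation}
Indeed, write $d=pd'$. The sum of $1/d'$ is at most $\prod_{z\leq p\leq N^2}(1-1/p)^{-1}\ll1$. For given $d'$, Mertens' theorem in progressions bounds the sum of $1/p$ by $\log(2/\delta)/\varphi(W)+o(1)$ in the first case, and by $2\eta/\delta+o(1)$ in the second.

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $\cA'$ consist of those $v\in\cA$ for which no $F_j(Mv)^*$ has a divisor in $(N^{1-\eta},N^{1+\eta}]$. Apply Lemma \ref{lem:divisors} with $1/2$ in place of $\eta$, and use the second estimate in \eqref{eq:mertens}. This shows that $|\cA'|\geq|\cA|/2$ for a suitable $\eta<1/4$ depending only on $G$, which we now fix.

If $\chi$ is real, $n>1$ and $\chi(n)=1$, then pairing $d$ with $n/d$ gives
$$\tfrac12r_\chi(n)=1+\sum_{d\mid n,\ 1<d\leq\sqrt n}\chi(d),$$
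where a term with $d^2=n$ is counted with weight $1/2$. For an admissible tuple and $v\in\cA'$ we may therefore write
$$R_j(v):=\prod_{f\in\cF,\ f\mid F_j}\tfrac12r_{\chi_j}(f(Mv)^*)=1+\sum_{d\mid F_j(Mv)^*,\ d>1}\kappa_j(v,d)\chi_j(d).$$
The coefficients $\kappa_j(v,d)\geq0$ do not depend on the characters. As $F_j(Mv)^*$ has $O(1)$ prime factors, both $\kappa_j$ and $R_j$ are $O(1)$.

We claim that $\kappa_j(v,d)=0$ unless $d\leq N^{2-\eta}$. If $F_j$ is cubic, then only $d\leq N^{3/2+o(1)}$ occur. Otherwise $d$ is a product of at most two divisors of $F_j(Mv)^*$ of size at most $N^{1+o(1)}$. By the definition of $\cA'$, each is at most $N^{1-\eta}$, and the claim follows. This is where the restriction on the degrees is needed.

Telescoping the product, we have
$$\E_{v\in\cA'}\prod_{j=1}^rR_j(v)=1+\sum_{j=1}^r\Sigma_j,\qquad
\Sigma_j=\sum_{\beta\in(\Z/W\Z)^\times}m_j(\beta)\chi_j(\beta),$$
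where
$$m_j(\beta)=\E_{v\in\cA'}\prod_{i<j}R_i(v)\sum_{d>1,\ d\equiv\beta\Mod{W}}\kappa_j(v,d).$$
The function $m_j$ does not depend on $\chi_j$. By Lemma \ref{lem:divisors} and \eqref{eq:mertens}, we have $|m_j(\beta)|\leq C_0/\varphi(W)$ for large $N$, with $C_0$ depending only on $G$. Parseval's identity now yields
$$\sum_{\chi\Mod{W}}\Big|\sum_\beta m_j(\beta)\chi(\beta)\Big|^2=\varphi(W)\sum_\beta|m_j(\beta)|^2\leq C_0^2 .$$

Let $E_j$ be the set of admissible tuples with $|\Sigma_j|\geq1/(2r)$. It has the property required in the proposition, with $C=\lceil4r^2C_0^2\rceil$. For an admissible tuple outside all the $E_j$, the mean of $\prod_jR_j$ exceeds $1/2$, so $\prod_jR_j(v)>0$ for $\gg|\cA|$ points $v$. Each of them gives a point $x=Mv\in\Omega$ satisfying (a) and (b). A line contains $O_\cB(N)$ points of $\cX$, so at least $N^{1-o(1)}$ of these $x$ are pairwise non-proportional.

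There are only finitely many tuples of characters modulo $W$, and each tuple that is not good admits only finitely many such directions. For $N$ large enough, every admissible tuple that is not good therefore lies in some $E_j$.
\end{proof}

\section{Rational points}
Given $G$ as in \eqref{eq:G}, choose $w_1\geq w_0$ with the following property:
\begin{equation}\label{eq:weil}
\begin{gathered}
\text{for $p>w_1$ and any signs $\sigma(f)=\pm1$, there is}\\
\text{$x\in\Z_p^2$ with $\big(\tfrac{f(x)}p\big)=\sigma(f)$ for all $f\in\cF$.}
\end{gathered}
\end{equation}
This is possible because, by Weil's bound, the Legendre symbol of a non-empty product of distinct members of $\cF$ has sum $O(p^{3/2})$ over $\FF_p^2$. Let $S(w)$ consist of $\infty$ and the primes $p\leq w$. In this section $v$ denotes a place, and $(\cdot,\cdot)_v$ is the Hilbert symbol.

Suppose that we are given points $x_v$ with $G(x_v)\neq0$ for $v\in S(w)$, where $x_\infty\in\R^2$ and $x_p\in\Z_p^2$. We can choose $W,b,\cC$ as in \S\ref{sec:W} so that every $x\in\Omega$ is as close as we please to each $x_p$, and to $x_\infty$ in direction. In particular we may arrange that $f(x)/f(x_v)$ is a square in $\QQ_v$ for all $f\in\cF$ and $v\in S(w)$. We then say that $\Omega$ \emph{approximates} $(x_v)$.

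A square-free integer $a$ without prime factors above $w$ defines a real character $\chi_a=(\frac a\cdot)$ modulo $W$, and distinct $a$ give distinct characters. By Hilbert reciprocity,
\begin{equation}\label{eq:reciprocity}
\chi_a(f(x)^*)=\prod_{p>w}(a,f(x))_p=\prod_{v\in S(w)}(a,f(x_v))_v\qquad(x\in\Omega).
\end{equation}
Moreover,
\begin{equation}\label{eq:outside}
(a,f(x))_p=1\quad\text{for all }p>w
\end{equation}
if either $r_{\chi_a}(f(x)^*)>0$, or $f(x)^*$ is a prime times a square and $\chi_a(f(x)^*)=1$. Indeed, in both cases every prime with $\chi_a(p)=-1$ divides $f(x)$ to an even power.

\begin{proof}[Proof of Theorem \ref{thm:surface}]
After multiplying $P$ by a square, we may suppose that it has integer coefficients. Let $\widetilde P(x)=x_2^{2k}P(x_1/x_2)$, where $k=\lceil(\deg P)/2\rceil$. Write $\widetilde P=\prod_{f\in\cF_0}f$ with integral forms $f$ that are irreducible over $\QQ$, absorbing the constant in one of them. After adjoining auxiliary linear or quadratic factors if necessary, we obtain a form $G$ as in \eqref{eq:G} with $r=1$ and $\cF\supset\cF_0$. Enlarge $w_1$ so that $S\subset S(w_1)$, and put $U_v=\QQ_v$ for $v\notin S$.

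Suppose that the theorem fails for infinitely many $a$. Infinitely many of them have the same class in $\QQ_v^\times/\QQ_v^{\times2}$ for every $v\in S(w_1)$. From these choose $a_1,\dots,a_{C+1}$, where $C$ is the constant of Proposition \ref{prop:main}, so that $a_n$ has a prime factor $p_n>w_1$ not dividing $a_1\cdots a_{n-1}$. Let $w$ exceed all prime factors of the $a_n$.

For $v\in S(w_1)$, local solubility provides a point $x_v$, integral if $v$ is finite, whose ratio of coordinates lies in $U_v$, and such that $(a_n,\widetilde P(x_v))_v=1$ for all $n$. After a small perturbation $G(x_v)\neq0$. For the primes $w_1<p\leq w$ other than the $p_n$, use \eqref{eq:weil} to make every $f(x_p)$ the square of a unit. At $p=p_n$, make $f(x_p)$ a unit with Legendre symbol $\sigma_n(f)$, where the signs are defined recursively by
\begin{equation}\label{eq:signs}
\sigma_n(f)=\prod_{v\in S(w_1)}(a_n,f(x_v))_v\prod_{i<n,\ p_i\mid a_n}\sigma_i(f).
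\end{equation}
By induction on $n$, we have $\prod_{f\in\cF_0}\sigma_n(f)=1$. So $\widetilde P(x_p)$ is a square for all $w_1<p\leq w$, and
\begin{equation}\label{eq:inside}
(a_n,\widetilde P(x_v))_v=1\qquad(v\in S(w),\ 1\leq n\leq C+1).
\end{equation}

Let $\Omega$ approximate $(x_v)$, so closely that $x_2\neq0$ and $x_1/x_2\in U_v$ for all $x\in\Omega$ and $v\in S$. Since $p_i\nmid a_n$ for $i>n$, equations \eqref{eq:reciprocity} and \eqref{eq:signs} give $\chi_{a_n}(f(x)^*)=1$ for all $n$, all $f\in\cF$ and all $x\in\Omega$. In particular the $C+1$ characters $\chi_{a_n}$ are admissible. By Proposition \ref{prop:main} one of them, say $\chi_{a_n}$, is good.

For a point $x$ satisfying (a) and (b), we have \eqref{eq:outside} with $a=a_n$ for every $f\in\cF$. Together with \eqref{eq:inside}, this shows that $(a_n,\widetilde P(x))_v=1$ at all places. By the Hasse--Minkowski theorem, the conic $y^2-a_nz^2=P(x_1/x_2)$ has a rational point, and hence infinitely many. This happens for infinitely many values of $x_1/x_2$, which contradicts the choice of $a_n$.
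\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadrics}]
Choose auxiliary forms $L_1$ and $Q$ so that $G=L_1QF_1\cdots F_r$ has no repeated factor. Sort the everywhere locally soluble tuples $(a_j)$ according to the classes of the $a_j$ in $\QQ_v^\times/\QQ_v^{\times2}$ for $v\in S(w_1)$. There are $O(1)$ types, and we consider one of them.

For $v\in S(w_1)$ choose $x_v$ with $G(x_v)\neq0$ and $(a_j,F_j(x_v))_v=1$ for all $j$. Scaling by a square makes $x_v$ integral when $v$ is finite. Put $w=\max(H,w_1)$. For $w_1<p\leq w$, use \eqref{eq:weil} to make every $f(x_p)$ a non-zero square. Let $\Omega$ approximate $(x_v)$.

By \eqref{eq:reciprocity}, every tuple of the given type in $[-H,H]^r$ yields an admissible tuple $(\chi_{a_1},\dots,\chi_{a_r})$. By Proposition \ref{prop:main}, all but at most $rC(2H)^{r-1}$ of them are good. For a good tuple, \eqref{eq:outside} and the Hasse--Minkowski theorem show that all the conics in \eqref{eq:system} are soluble for infinitely many non-proportional $x$. The same is then true for $\lambda^2x$ with $\lambda\in\QQ^\times$. These points are Zariski dense in the plane, and rational points are Zariski dense in the fibre above each of them.
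\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threefold}]
Let local points $(u_v,t_v,y_v,z_v)$ be given at all places, and let $S$ be a finite set of places at which they are to be approximated. By \eqref{eq:weil}, we may enlarge $S$ so that $\infty\in S$ and $P$ takes a non-zero square value on $\QQ_p$ for every $p\notin S$. Let $U_v$ be a small neighbourhood of $t_v$ for $v\in S$.

The polynomial $g$ has a simple root modulo infinitely many primes $p\notin S$. For each of them, weak approximation gives $u\in\QQ$ close to $u_v$ for $v\in S$, with $\ord_pg(u)=1$. The values $g(u)$ thus represent infinitely many square classes, and each of these satisfies the local hypothesis of Theorem \ref{thm:surface}. Hence for one such $u$ there is a rational $t\in\bigcap_{v\in S}U_v$ for which the conic $y^2-g(u)z^2=P(t)$ has a rational point. By the implicit function theorem this conic has a $\QQ_v$-point close to $(y_v,z_v)$ for $v\in S$. Weak approximation on the conic completes the proof.
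\end{proof}

\end{document}
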